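# The Luo–Tian theorem for Q-curvature in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prescribe at least three conical points on $S^n$, $n\ge3$, with angles less than $2\pi$. We prove that a conformal metric of Q-curvature $(n-1)!$ with these singularities exists if and only if Troyanov's condition holds, and that it is unique and nondegenerate. This extends the Luo–Tian theorem from $S^2$ to all dimensions and proves, for the sphere, the nonexistence expected by Fang and Ma. The conical points may be replaced by any positive measure whose support has at least three points. The proof rests on an identity comparing a metric with all of its Kelvin transforms. The identity also gives the sharp bound $\lambda_1(P_g)\ge n\min Q_g$ for the critical GJMS operator.

## 1. Introduction

Let $n\ge3$. Let $g_0$ be the round metric on $S^n\subset\mathbb R^{n+1}$ and $\sigma$ its volume measure, normalized to have mass one. The critical GJMS operator $P$ multiplies spherical harmonics of degree $l$ by $l(l+1)\cdots(l+n-1)$. It is the Paneitz operator when $n=4$, and it is nonlocal when $n$ is odd. For $g=e^{2u}g_0$,
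$$P_g=e^{-nu}P,\qquad Q_g=e^{-nu}\big(Pu+(n-1)!\big).$$

For a finite Borel measure $\nu\ge0$ on $S^n$, we study
$$Pu+(n-1)!=(n-1)!\,\big(e^{nu}+\nu\big).\tag{$E_\nu$}$$
A *solution* is a function $u\in L^1$ with $e^{nu}\in L^1$ that satisfies $(E_\nu)$ in distributions. Here a function $h$ is identified with the measure $h\sigma$.

The main example is $\nu=\frac12\sum_{i=1}^N\beta_i\delta_{p_i}$, with distinct points $p_i$ and $0<\beta_i<1$. Solutions are then metrics of Q-curvature $(n-1)!$ with $u=-\beta_i\log|x-p_i|+O(1)$ near $p_i$, that is, with cone angles $2\pi(1-\beta_i)$. *Troyanov's condition* is
$$\sum_i\beta_i<2\qquad\text{and}\qquad \beta_i<\sum_{l\ne i}\beta_l\quad\text{for every }i.\tag{T}$$

### Previous results

For $n=2$ and $N\ge3$, Troyanov [T] proved that (T) implies existence. Luo and Tian [LT] proved that (T) is necessary and that the metric is unique. Their proof uses convex polytopes in $S^3$.

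In higher dimensions the following was known.

- **Existence under (T)** is due to Hyder–Lin–Wei [HLW] and, for $n=4$, Fang–Ma [FM].
- **Two conical points.** Hyder–Mancini–Martinazzi [HMM] constructed radial solutions and proved a volume identity that forces the two angles to agree. Fang–Ma [FM] classified the solutions for $n=4$. Li–Li–Wei–Yang [LLWY] recently proved, for all $n\ge3$, that the radial solution is unique up to dilation.
- **Constant density.** If $\nu=t\sigma$ with $0<t<1$, all solutions are constant. See [GHLWXY], which also treats $-1\le t<0$, and the references there.

Fang and Ma write that they "expect some nonexistence results for constant Q-curvature metric in supercritical cases and critical cases with more than 3 singular points". On the sphere, these are the cases where the second part of (T) fails. To my knowledge, for $N\ge3$ neither the necessity of (T) nor uniqueness was known in any dimension $n\ge3$.

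### New results

Write $|\nu|=\nu(S^n)$ and $a(\nu)=\max_p\nu(\{p\})$.

**Theorem 1.** *Let $n\ge3$, and let $\nu\ge0$ be a finite measure whose support has at least three points. Then $(E_\nu)$ has a solution if and only if*
$$2a(\nu)<|\nu|<1.\tag{1}$$
*The solution is unique. It is nondegenerate: the equation $P\chi=n!\,e^{nu}\chi$ has no nonzero solution $\chi\in H^{n/2}(S^n)$.*

For conical data, (1) is exactly (T). The new assertions in that case are necessity, uniqueness and nondegeneracy.

The proof also yields a Lichnerowicz–Obata theorem for Q-curvature and an extension of Beckner's inequality.

**Theorem 2.** *For every smooth metric $g$ conformal to $g_0$, the first nonzero eigenvalue of $P_g$ satisfies*
$$\lambda_1(P_g)\ge n\min Q_g.$$
*Equality holds if and only if $g$ is a constant multiple of the pullback of $g_0$ by a Möbius map.*

**Theorem 3.** *Let $u$ solve $(E_\nu)$ for some $\nu\ge0$. For example, $e^{2u}g_0$ may be any smooth metric with $Q\ge(n-1)!$. Put $\mu=e^{nu}\sigma$ and $m=\mu(S^n)$. Then for all $\chi\in H^{n/2}(S^n)$,*
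$$m\log\Big(\frac1m\int e^{\chi-\bar\chi}\,d\mu\Big)\le\frac1{2\,n!}\int\chi P\chi\,d\sigma,\qquad \bar\chi=\frac1m\int\chi\,d\mu.\tag{2}$$

### Method

Our argument has a parallel in the work of Gluck and Marasinghe [GM, Lemma 4.7 and §5]. They write a solution as a logarithmic potential and compare it with its Kelvin transforms. The missing volume enters the comparison as an extra term of definite sign. That sign, in place of a Pohozaev identity, gives rigidity.

In our notation their defect $\nu$ is a point mass at infinity, so spheres can be moved toward it or away from it. A defect spread over many points gives no such direction of motion. Our argument also involves a Kelvin comparison and a signed defect, but uses all spheres at once. For each pair $x,y$ we compare across an inversion exchanging $x$ and $y$, square the difference, and integrate over all pairs. Combined with Bochner's formula, this gives an exact identity in which $\nu$ has a favourable sign wherever it lies (Proposition 6).

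The identity shows that every solution is stable. The passage from stability to uniqueness and an energy lower bound follows the pattern of Bando–Mabuchi [BM] in Kähler geometry.

## 2. Preliminaries

On $S^n$, $|x-y|$ denotes chordal distance. For a finite signed measure $\eta$ put
$$G\eta(x)=-2n\int\log|x-y|\,d\eta(y).$$
The kernel of $P$ consists of the constants, and the standard formula for its Green function reads
$$PG\eta=n!\,\big(\eta-\eta(S^n)\sigma\big).\tag{3}$$

On $H^{n/2}(S^n)$ put
$$(\psi,\chi)=\frac1{n!}\int\psi P\chi\,d\sigma,\qquad \|\psi\|^2=(\psi,\psi).$$
The subspace $H$ of functions with $\int\psi\,d\sigma=0$ is a Hilbert space. It embeds compactly in $L^s$ for every $s<\infty$.

Beckner's inequality [B, CL] states that
$$\log\int e^\psi d\sigma\le\int\psi\,d\sigma+\tfrac12\|\psi\|^2.\tag{4}$$
Equality holds exactly when $e^\psi$ is a constant multiple of the Jacobian of a Möbius map.

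**Lemma 4.** *Let $\eta\ge0$ be finite. For each $p$ there is $c>0$ with $e^{G\eta}\ge c\,|x-p|^{-2n\eta(\{p\})}$. If $q\ge1$ and $2q\,a(\eta)<1$, then $e^{G\eta}\in L^q$.*

*Proof.* The first claim follows from $|x-y|\le2$.

For the second, every point $z$ has a ball $B(z,2r)$ of $\eta$-mass $t<1/(2q)$. On $B(z,r)$, the potential of the part of $\eta$ outside $B(z,2r)$ is bounded. If $t>0$, Jensen's inequality gives, for $x\in B(z,r)$,
$$e^{qG\eta(x)}\le \frac Ct\int_{B(z,2r)}|x-y|^{-2nqt}\,d\eta(y).$$
This is integrable in $x$ because $2nqt<n$. Finitely many such balls cover $S^n$. ∎

Let $u$ solve $(E_\nu)$, and put $\mu=e^{nu}\sigma$ and $m=\mu(S^n)$. Testing with $1$ and using (3), we get
$$m=1-|\nu|>0,\qquad nu=G(\mu+\nu)+\text{const}.\tag{5}$$
Since $e^{nu}$ is integrable, the first part of Lemma 4 gives $a(\nu)<\frac12$. Since $\mu$ has no atoms, the second part gives $e^{nu}\in L^q$ for some $q>1$.

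**Lemma 5.** *Let $T_\varepsilon$ be the heat semigroup of $S^n$, and let $u$ and $q$ be as above. Then $u_\varepsilon=T_\varepsilon u$ is smooth and solves $(E_{\nu_\varepsilon})$ for a smooth measure $\nu_\varepsilon\ge T_\varepsilon\nu$. Along a sequence $\varepsilon\to0$, we have $e^{nu_\varepsilon}\to e^{nu}$ in $L^q$.*

*Proof.* Since $T_\varepsilon$ commutes with $P$, the equation holds with
$$\nu_\varepsilon=T_\varepsilon\nu+T_\varepsilon(e^{nu})-e^{nu_\varepsilon}.$$
By Jensen's inequality, $e^{nu_\varepsilon}\le T_\varepsilon(e^{nu})$. The right side of this inequality converges in $L^q$, and $u_\varepsilon\to u$ almost everywhere along a sequence. Vitali's theorem finishes the proof. ∎

## 3. Comparison with all Kelvin transforms

In this section $g=e^{2u}g_0$ is smooth, $\mu=e^{nu}\sigma$, and $\nu$ is the smooth measure defined by $(E_\nu)$. No sign condition on $\nu$ is needed. The measure $\kappa=\mu+\nu$ has total mass one.

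Use stereographic coordinates from any pole, and write
$$g=e^{2v}|dx|^2,\qquad d\mu=\rho\,dx,\qquad \rho=e^{nv}/|S^n|.$$
Derivatives and norms without a subscript $g$ are Euclidean. The chordal distance is $|x-y|\sqrt{h(x)h(y)}$ with $h=2/(1+|x|^2)$, and $v=u+\log h$. So (5) becomes
$$v(x)=-2\int_{\mathbb R^n}\log|x-y|\,d\kappa(y)+\text{const}.\tag{6}$$

For $x\ne y$ in $\mathbb R^n$ put
$$r=|x-y|,\qquad e=\frac{x-y}{r},\qquad k=k(x,y)=\frac{x-y}{r^2},\qquad J=I-2e\otimes e.$$
Then $\nabla_x\log r=k$, $\ \nabla_xk=J/r^2$ and $\operatorname{div}_xk=(n-2)/r^2$.

For vectors $b,b'$ let $(b\wedge b')_{il}=b_ib'_l-b_lb'_i$. For antisymmetric matrices let $\langle\omega,\omega'\rangle=\frac12\omega_{il}\omega'_{il}$, with repeated indices summed. Then
$$|b\wedge b'|^2=|b|^2|b'|^2-(b\cdot b')^2,\qquad \langle\omega,b\wedge b'\rangle=\omega_{il}b_ib'_l,$$
and
$$\langle\omega,J\omega'J\rangle=\langle\omega,\omega'\rangle-2e_ie_l\,\omega_{is}\omega'_{ls}.\tag{7}$$

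Let $\varphi\in C^\infty(S^n)$ satisfy $\int\varphi\,d\mu=0$, and solve $-\Delta_gf=\varphi$ on $S^n$. Define
$$X=\nabla_gf=e^{-2v}\nabla f,\qquad \xi(x,y)=k(x,y)+\tfrac12\nabla v(x),$$
$$\alpha(x,y)=\xi(x,y)\wedge X(x),\qquad \alpha^*(x,y)=J\alpha(y,x)J.$$

The quantity $\alpha^*$ is $\alpha$ computed for a Kelvin transform. To see this, let $\tau$ be an inversion exchanging $x$ and $y$, so that $d\tau_x=|\tau'(x)|J$. We have $\xi=\nabla_x\ell$, where $\ell(x,y)=\log r+\frac12(v(x)+v(y))$. The Kelvin transform
$$(v,f)\mapsto(v\circ\tau+\log|\tau'|,\ f\circ\tau)$$
replaces $\ell$ by $\ell(\tau\cdot,\tau\cdot)$. It therefore replaces $\xi(x,y)$ by $|\tau'(x)|J\xi(y,x)$ and $X(x)$ by $|\tau'(x)|^{-1}JX(y)$. Their wedge product is $\alpha^*(x,y)$.

Finally, let $\mathcal E(\varphi)=\int\varphi\,G(\varphi\mu)\,d\mu$, and let $\mathring\nabla_g^2f$ denote the trace-free Hessian.

**Proposition 6.** *With this notation,*
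$$\begin{aligned}\frac{n-1}{n}\Big(\int\varphi^2d\mu-\mathcal E(\varphi)\Big)={}&\int|\mathring\nabla^2_gf|_g^2\,d\mu+2(n-2)\iint|\alpha-\alpha^*|^2\,d\mu(x)\,d\mu(y)\\&+4(n-2)\iint|\alpha|^2\,d\mu(x)\,d\nu(y).\end{aligned}\tag{8}$$

*Proof.* At infinity the densities of $\mu$ and $\nu$ are $O(|x|^{-2n})$, while $\nabla v=O(|x|^{-1})$ and $X=O(|x|^2)$. So the integral of $|\alpha|^2$ in $y$, against the absolute value of either density, is $O(1+|x|^2)$. Since $n\ge3$, all integrals in (8) converge absolutely.

**Step 1: the Ricci tensor.** Put $M(x)=\int k\otimes k\,d\kappa(y)$. Differentiating (6) gives
$$\nabla v=-2\int k\,d\kappa(y),\qquad \nabla^2v=4M-2(\operatorname{tr}M)I,\qquad \Delta v=-2(n-2)\operatorname{tr}M.$$
Since $\kappa$ has mass one,
$$C(x):=\int\xi\otimes\xi\,d\kappa(y)=M-\tfrac14\nabla v\otimes\nabla v.$$
The formula for a conformal change of metric now yields
$$\begin{aligned}\operatorname{Ric}_g&=-(n-2)(\nabla^2v-\nabla v\otimes\nabla v)-\big(\Delta v+(n-2)|\nabla v|^2\big)I\\&=4(n-2)\big((\operatorname{tr}C)I-C\big).\end{aligned}$$
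(Compare Li–Xu [LX], who show that nonnegative Q-curvature gives nonnegative sectional curvature for metrics given by logarithmic potentials.) Hence
$$\operatorname{Ric}_g(X,X)=4(n-2)\int|\alpha|^2\,d\kappa(y).$$
The integrated Bochner formula on $(S^n,g)$ therefore reads
$$\frac{n-1}n\int\varphi^2d\mu=\int|\mathring\nabla_g^2f|_g^2\,d\mu+4(n-2)\iint|\alpha|^2\,d\mu(x)\,d\kappa(y).\tag{9}$$

**Step 2: the cross term.** We claim that
$$4(n-2)\iint\langle\alpha,\alpha^*\rangle\,d\mu\,d\mu=\frac{n-1}{n}\,\mathcal E(\varphi).\tag{10}$$
Put
$$j=\rho X=|S^n|^{-1}e^{(n-2)v}\nabla f,\qquad \omega_{il}=\partial_ij_l-\partial_lj_i,\qquad \gamma=\frac1{2(n-2)}.$$
Then $\operatorname{div}j=-\rho\varphi$ and $\omega=(n-2)\nabla v\wedge j$. Using $Jk=-k$ and $k\wedge Jb=k\wedge b$, we obtain
$$\rho(x)\alpha(x,y)=k\wedge j(x)+\gamma\,\omega(x),\qquad \rho(y)\alpha^*(x,y)=k\wedge j(y)+\gamma\,J\omega(y)J.$$
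Thus the conformal factor now appears only through $j$.

We have $j=O(|x|^{2-2n})$ and $\nabla j=O(|x|^{1-2n})$, so both are bounded and integrable. Since $n\ge3$, the kernels $\log r$, $k$ and $e\otimes e$ lie in $W^{1,1}_{\rm loc}$. Hence the integrals below converge absolutely, and integration by parts produces no boundary terms. For the rest of this step, double integrals with no measure indicated are with respect to $dx\,dy$.

Expanding the product, and using $J(k\wedge b)J=-k\wedge b$ in the third term, gives
$$\iint\langle\alpha,\alpha^*\rangle\,d\mu\,d\mu=I_1+\gamma I_2-\gamma I_3+\gamma^2I_4,$$
where
$$I_1=\iint\langle k\wedge j(x),k\wedge j(y)\rangle,\qquad I_2=\iint\langle\omega(x),k\wedge j(y)\rangle,$$
$$I_3=\iint\langle k\wedge j(x),\omega(y)\rangle,\qquad I_4=\iint\langle\omega(x),J\omega(y)J\rangle.$$
Set
$$A=\iint\frac{j(x)\cdot j(y)}{r^2},\qquad B=\iint\frac{j(x)\cdot Jj(y)}{r^2}.$$
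Since $I-e\otimes e=\frac12(I+J)$, we have $I_1=\frac12(A+B)$. Integrating by parts in $x$,
$$I_2=\iint(\partial_ij_l-\partial_lj_i)(x)\,k_i\,j_l(y)=B-(n-2)A.$$

By (7) and $\int\omega\,dx=0$,
$$I_4=-2\iint e_ie_l\,(\partial_ij_s-\partial_sj_i)(x)\,\omega_{ls}(y).$$
We integrate by parts in $x$, using
$$\partial_i(e_ie_l)=(n-1)k_l,\qquad \partial_s(e_ie_l)=\delta_{is}k_l+\delta_{ls}k_i-\frac2r\,e_ie_le_s.$$
The last two terms are symmetric in $l,s$, so they vanish against $\omega_{ls}(y)$. Therefore
$$I_4=2\big((n-1)-1\big)\iint k_l\,j_s(x)\,\omega_{ls}(y)=2(n-2)I_3.$$
So $\gamma^2I_4=\gamma I_3$, and the last two terms of the expansion cancel. The multiples of $A$ cancel as well:
$$\iint\langle\alpha,\alpha^*\rangle\,d\mu\,d\mu=\frac{A+B}2+\frac{B-(n-2)A}{2(n-2)}=\frac{n-1}{2(n-2)}\,B.$$

Finally, $J/r^2=-\nabla_x\nabla_y\log r$, so
$$B=-\iint\log r\ \operatorname{div}j(x)\,\operatorname{div}j(y)=\frac{\mathcal E(\varphi)}{2n}.$$
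Euclidean and chordal distance give the same value here because $\int\varphi\,d\mu=0$. This proves (10).

**Step 3: conclusion.** Since $|\alpha^*(x,y)|=|\alpha(y,x)|$,
$$\iint|\alpha|^2\,d\mu\,d\mu=\frac12\iint|\alpha-\alpha^*|^2\,d\mu\,d\mu+\iint\langle\alpha,\alpha^*\rangle\,d\mu\,d\mu.$$
Write $\kappa=\mu+\nu$ in (9), and insert this equality and (10). ∎

## 4. Every solution is stable

For $\mu=e^{nu}\sigma$ and $\psi\in H^{n/2}$, let $\bar\psi$ be the $\mu$-mean of $\psi$, and put
$$D_\mu(\psi)=\|\psi\|^2-\int(\psi-\bar\psi)^2\,d\mu.$$

**Proposition 7.** *Let $u$ solve $(E_\nu)$ with $\nu\ge0$. Then $D_\mu\ge0$. If the support of $\nu$ has at least three points, then $D_\mu(\psi)>0$ for every nonconstant $\psi$.*

*Proof.* **Smooth case.** Suppose $u$ and $\psi$ are smooth. Put $\varphi=\psi-\bar\psi$ and $w=G(\varphi\mu)$. By (3), $(w,\psi)=\int\varphi^2d\mu$ and $\|w\|^2=\mathcal E(\varphi)$. Expanding $\|\psi-w\|^2\ge0$ and using (8), we obtain
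$$D_\mu(\psi)\ge\int\varphi^2d\mu-\mathcal E(\varphi)\ge\frac{4n(n-2)}{n-1}\iint|\alpha|^2\,d\mu(x)\,d\nu(y)\ge0.\tag{11}$$

**General case.** Take $u_\varepsilon$ and $\nu_\varepsilon$ from Lemma 5. Put $\mu_\varepsilon=e^{nu_\varepsilon}\sigma$ and $\psi_\varepsilon=T_\varepsilon\psi$. Then $\psi_\varepsilon\to\psi$ in $H^{n/2}$, and hence in every $L^s$ with $s<\infty$. So $D_{\mu_\varepsilon}(\psi_\varepsilon)\to D_\mu(\psi)$, which gives $D_\mu(\psi)\ge0$.

**Strictness.** Suppose $D_\mu(\psi)=0$, and let $y_1,y_2,y_3$ be distinct points of the support of $\nu$. Choose the pole of the projection different from these points. Let $\varphi_\varepsilon,X_\varepsilon,\alpha_\varepsilon$ be the objects attached to $(u_\varepsilon,\psi_\varepsilon)$ as in the smooth case. By (11),
$$\iint|\alpha_\varepsilon|^2\,d\mu_\varepsilon(x)\,d\nu_\varepsilon(y)\to0.\tag{12}$$

Let $\Gamma\subset\mathbb R^n$ be the circle or line through $y_1,y_2,y_3$, and fix $x_0\notin\Gamma$. The map $y\mapsto x_0-k(x_0,y)$ is an inversion centred at $x_0$. Hence the three points $k(x_0,y_i)$ are not collinear. By continuity, there are $c>0$ and open neighbourhoods $U\ni x_0$ and $U_i\ni y_i$ such that
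$$\sum_{i=2,3}\big|\big(k(x,z_1)-k(x,z_i)\big)\wedge Y\big|^2\ge4c\,|Y|^2$$
for all $x\in U$, $z_i\in U_i$ and $Y\in\mathbb R^n$.

The gradient of the conformal factor cancels in differences:
$$\alpha_\varepsilon(x,z_1)-\alpha_\varepsilon(x,z_i)=\big(k(x,z_1)-k(x,z_i)\big)\wedge X_\varepsilon(x).$$
Consequently
$$\sum_{i=1}^3|\alpha_\varepsilon(x,z_i)|^2\ge c\,|X_\varepsilon(x)|^2.$$
Since $\nu_\varepsilon\ge T_\varepsilon\nu$ and $T_\varepsilon\nu\to\nu$ weakly, we have $\liminf\nu_\varepsilon(U_i)\ge\nu(U_i)>0$. Average the last inequality over $z_i\in U_i$ with respect to $\nu_\varepsilon$, and integrate over $x\in U$. By (12),
$$\int_U|X_\varepsilon|^2\,d\mu_\varepsilon\to0.$$

For every $\zeta\in C_c^\infty(U)$ it follows that
$$\int\zeta\,(\psi-\bar\psi)\,d\mu=\lim\int\zeta\varphi_\varepsilon\,d\mu_\varepsilon=\lim\int\nabla\zeta\cdot X_\varepsilon\,d\mu_\varepsilon=0.$$
So $\psi=\bar\psi$ almost everywhere in $U$. As $x_0\notin\Gamma$ was arbitrary and $\Gamma$ has measure zero, $\psi$ is constant. ∎

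## 5. Existence, uniqueness and nondegeneracy

Let $\nu\ge0$ satisfy $|\nu|<1$ and $a(\nu)<\frac12$. By Section 2, both conditions are necessary for solvability. Put $m=1-|\nu|$ and $K=e^{G\nu}$. By Lemma 4, $K\in L^q$ for some $q>1$. For $\psi\in H$ define
$$F_\nu(\psi)=\tfrac12\|\psi\|^2-m\log\int Ke^\psi d\sigma,\qquad \mu_\psi=\frac{mKe^\psi\,\sigma}{\int Ke^\psi d\sigma}.$$

By (4), $e^{|\psi|}$ is bounded in each $L^s$, $s<\infty$, on bounded subsets of $H$. With Hölder's inequality and the compact embeddings, this shows that $\psi\mapsto e^\psi$ is a smooth map $H\to L^s$ taking weakly convergent sequences to strongly convergent ones. Thus $F_\nu$ is smooth, and $\nabla F_\nu$ is the identity minus a compact map. Its derivatives are
$$F_\nu'(\psi)\chi=(\psi,\chi)-\int\chi\,d\mu_\psi,\qquad F_\nu''(\psi)[\chi,\chi]=D_{\mu_\psi}(\chi).$$

Critical points of $F_\nu$ correspond bijectively to solutions of $(E_\nu)$ through $e^{nu}\sigma=\mu_\psi$. Indeed, $\psi$ is critical exactly when $P\psi=n!(\mu_\psi-m\sigma)$. In that case $nu=G\nu+\psi+\text{const}$, and (3) gives $(E_\nu)$.

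Conversely, let $u$ be a solution and $\mu=e^{nu}\sigma$. Since $e^{nu}\in L^q$ for some $q>1$, there is a unique $\psi\in H$ with $(\psi,\chi)=\int\chi\,d\mu$ for all $\chi\in H$. Then $\psi=G\mu+\text{const}$, and (5) gives $\mu=\mu_\psi$.

If the support of $\nu$ has at least three points, then at each critical point $\psi$ there is $\delta>0$ with
$$F_\nu''(\psi)[\chi,\chi]\ge\delta\|\chi\|^2\qquad(\chi\in H).\tag{13}$$
This holds because the Hessian is the identity minus a compact self-adjoint operator, and it is positive on nonzero vectors by Proposition 7.

**Proposition 8.** *If (1) holds, then $F_\nu$ has exactly one critical point, and it is the global minimizer.*

*Proof.* Condition (1) forces the support of $\nu$ to have at least three points, so (13) applies.

Coercivity follows as in [T]. Choose $q$ with $2a(\nu)<1/q<|\nu|$, and let $q'$ be the conjugate exponent. Then $K\in L^q$ and $mq'<1$. By Hölder's inequality and (4),
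$$F_\nu(\psi)\ge\tfrac12(1-mq')\|\psi\|^2-m\log\|K\|_{L^q}.$$

Consider the flow $\dot\psi=-\nabla F_\nu(\psi)$ on $H$. Along an orbit,
$$\int\|\dot\psi\|^2dt\le F_\nu(\psi(0))-\inf F_\nu.$$
So the orbit exists for all $t\ge0$, and $\nabla F_\nu(\psi(t_i))\to0$ for some sequence $t_i\to\infty$. The orbit is bounded by coercivity. Since $\nabla F_\nu$ is the identity minus a compact map, a subsequence of $\psi(t_i)$ converges to a critical point $\psi_*$.

By (13), on an open ball around $\psi_*$ we have
$$(\nabla F_\nu(\psi),\psi-\psi_*)\ge\tfrac\delta2\|\psi-\psi_*\|^2.$$
Every orbit that enters this ball converges to $\psi_*$. Hence every orbit converges to a critical point, and the basin of attraction of each critical point is open.

These basins are nonempty and disjoint, and they cover the connected space $H$. So there is exactly one critical point. It is the global minimizer because $F_\nu$ decreases along orbits. ∎

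This proves existence and uniqueness under (1).

For nondegeneracy, suppose $P\chi=n!\,e^{nu}\chi$. Testing with $1$ gives $\bar\chi=0$, and testing with $\chi$ gives $D_\mu(\chi)=0$. By Proposition 7, $\chi$ is constant, and so $\chi=0$.

## 6. Proofs of Theorems 3 and 2

*Proof of Theorem 3.* Let $\psi$ be the critical point of $F_\nu$ corresponding to $u$. Since $(\psi,\chi)=m\bar\chi$ for $\chi\in H$,
$$F_\nu(\psi+\chi)-F_\nu(\psi)=\tfrac12\|\chi\|^2-m\log\Big(\frac1m\int e^{\chi-\bar\chi}d\mu\Big).$$
Inequality (2) is unchanged when a constant is added to $\chi$. So (2) holds exactly when $\psi$ minimizes $F_\nu$. By Proposition 8, this is the case whenever $\nu$ satisfies (1).

For general $\nu$, take $u_\varepsilon$ from Lemma 5. The function $u_\varepsilon-\varepsilon$ solves the equation with the measure
$$\nu_\varepsilon+(1-e^{-n\varepsilon})e^{nu_\varepsilon}\sigma.$$
This measure has a smooth positive density, and its mass is less than one by (5). It therefore satisfies (1), so (2) holds for $u_\varepsilon-\varepsilon$.

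Now $e^{n(u_\varepsilon-\varepsilon)}\to e^{nu}$ in $L^q$, while $\chi$ and $e^\chi$ belong to $L^{q'}$. Letting $\varepsilon\to0$ gives (2). ∎

We have also shown the following.

**Corollary 9.** *For every $\nu\ge0$, each solution of $(E_\nu)$ corresponds to a global minimizer of $F_\nu$.*

*Proof of Theorem 2.* Always $\lambda_1(P_g)>0$, so we may assume $\min Q_g>0$. Both sides scale in the same way, so we may normalize $\min Q_g=(n-1)!$. Then $g=e^{2u}g_0$, where $u$ solves $(E_\nu)$ with a smooth $\nu\ge0$. By Proposition 7,
$$\lambda_1(P_g)=\min_{\psi\ \text{nonconstant}}\frac{n!\,\|\psi\|^2}{\int(\psi-\bar\psi)^2d\mu}\ge n!.$$

If $\nu\ne0$, its support is infinite, and the inequality is strict. If $\nu=0$, Corollary 9 shows that $nu$ gives equality in (4). Then $g$ is a Möbius pullback of $g_0$. Conversely, such a metric has $\lambda_1=n!$. ∎

## 7. Necessity of Troyanov's condition

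Suppose $(E_\nu)$ has a solution. Then $|\nu|<1$ by (5), and $F_\nu$ is bounded below by Corollary 9. Let $a=a(\nu)=\nu(\{p\})$, and recall that $a<\frac12$.

**Step 1: $2a\le|\nu|$.** This step uses no assumption on the support of $\nu$.

Take stereographic coordinates with $p$ at the origin. For $0<\delta<1$ put
$$w_\delta(x)=n\log\frac{\delta(1+|x|^2)}{\delta^2+|x|^2},\qquad \Lambda=n\log\frac1\delta.$$
The function $e^{w_\delta}$ is the Jacobian on $S^n$ of the map $x\mapsto x/\delta$. Since $0\le w_\delta+\Lambda\le n\log(1+|x|^{-2})$, we have
$$\int w_\delta\,d\sigma=-\Lambda+O(1).$$
Equality in (4) then gives $\|w_\delta\|^2=2\Lambda+O(1)$.

Let $\psi_\delta=m\big(w_\delta-\int w_\delta\,d\sigma\big)$. On $\{|x|<\delta\}$ we have $\psi_\delta=2m\Lambda+O(1)$. By Lemma 4,
$$\int_{|x|<\delta}K\,d\sigma\ge c\,e^{-(1-2a)\Lambda}.$$
Therefore
$$F_\nu(\psi_\delta)\le m^2\Lambda-m(2m-1+2a)\Lambda+O(1)=m\big(|\nu|-2a\big)\Lambda+O(1).$$
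Let $\delta\to0$. Since $F_\nu$ is bounded below, $2a\le|\nu|$.

**Step 2: equality is impossible if the support has at least three points.** Suppose $2a=|\nu|$. Put $\nu_t=\nu+t\delta_p$ for $0\le t\le t_0$, where $t_0>0$ is so small that $|\nu_{t_0}|<1$ and $a+t_0<\frac12$.

The weights $K_t=e^{G\nu_t}=K|x-p|^{-2nt}$ are bounded by a constant multiple of $K_{t_0}$, which lies in $L^q$ for some $q>1$. By dominated convergence, $t\mapsto K_t$ is continuous in $L^q$. So $\nabla F_{\nu_t}(\psi)$ and its derivative in $\psi$ are jointly continuous in $(t,\psi)$.

At $t=0$ there is a critical point, and its Hessian is invertible by (13). The implicit function theorem gives a critical point of $F_{\nu_t}$, and hence a solution of $(E_{\nu_t})$, for small $t>0$. But
$$2a(\nu_t)=|\nu|+2t>|\nu|+t=|\nu_t|,$$
which contradicts Step 1.

Thus $2a(\nu)<|\nu|<1$. Together with Section 5, this completes the proof of Theorem 1. ∎
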